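# The higher genus Goeritz groups of the 3-sphere are not finitely presented

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every $g\ge3$ the genus $g$ Goeritz groups of the 3-sphere and of all lens spaces are not finitely presented. This disproves a conjecture recorded by Cho and Koda. More generally, in a 3-manifold with no $S^1\times S^2$ summand, a reducible Heegaard splitting has a finitely presented Goeritz group if and only if its genus is two. We also construct, in every genus $g\ge4$, Heegaard splittings of closed hyperbolic 3-manifolds whose Goeritz groups are not finitely generated.

## 1. Introduction

Let $M=V\cup_\Sigma W$ be a genus $g$ Heegaard splitting of a closed orientable 3-manifold. Its *Goeritz group* $\mathcal G$ is the group of isotopy classes of orientation-preserving diffeomorphisms of $M$ preserving $V$ and $W$. Equivalently, it is the group of mapping classes of $\Sigma$ that extend over both handlebodies. Minsky [Go] asked when $\mathcal G$ is finite, finitely generated, or finitely presented.

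### Previous results

The group $\mathcal G$ is known to be finitely presented for:

- the genus two splitting of $S^3$ (Akbas [Ak], Cho [Ch]);
- genus two splittings of non-prime manifolds, and indeed all reducible genus two splittings (Cho–Koda [CK1, CK2]);
- the genus $g$ splitting of $\#^g(S^1\times S^2)$, where it is the handlebody group (Wajnryb [Wj]);
- splittings of Hempel distance at least four, where it is finite (Johnson [J1]).

For $S^3$, finite generation was proved in genus three by Freedman–Scharlemann [FS]. A recent preprint of Iguchi [I3] on Powell's conjecture gives it in all genera. Finite generation is also known for genus three splittings of sums of two lens spaces [CZ], for once-stabilized splittings of high distance [J2], and for strongly irreducible splittings of hyperbolic manifolds [I1].

Two central problems remained. The first is the conjecture, stated in the introduction of [CK1], that the higher genus Goeritz groups of $S^3$ and of lens spaces are all finitely presented. The second is whether every Goeritz group is finitely generated, which is listed as open in [El, §4]. We answer both negatively.

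### Results

**Theorem A.** *For every $g\ge3$, the genus $g$ Goeritz groups of $S^3$ and of all lens spaces are not finitely presented. More generally, if $M$ has no $S^1\times S^2$ summand, then the Goeritz group of a reducible splitting of $M$ is finitely presented if and only if the splitting has genus two.*

The "if" direction is the theorem of Cho and Koda. The rest follows from a general criterion. A *meridian* of a handlebody is an essential boundary curve that bounds a disk in it.

**Theorem B.** *Suppose $\Sigma$ contains disjoint curves $\sigma,\tau_1,\tau_2$ whose union does not separate $\Sigma$, such that*

- *$\sigma$ is a meridian of $V$ but not of $W$;*
- *$\tau_1$ and $\tau_2$ are meridians of $W$, and $\tau_1$ is not a meridian of $V$.*

*Then $\mathcal G$ is not of type $FP_2$. In particular, it is not finitely presented.*

Theorem B applies to every stabilized splitting of genus $g\ge3$, except the genus $g$ splitting of $\#^{g-1}(S^1\times S^2)$. We do not decide that case.

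**Theorem C.** *For every $g\ge4$ there is a closed hyperbolic 3-manifold with a genus $g$ Heegaard splitting whose Goeritz group is not finitely generated.*

**A conflict with the literature.** Theorem B contradicts [I2, Corollary 1.4], which asserts finite presentation for once-stabilized splittings of high distance. That corollary is deduced from [I2, Theorem 1.3], a finite presentation statement for handlebodies. In Section 8 we disprove that statement by a short computation that is independent of the rest of this paper. Our results do not conflict with the main theorem of [I2], an amalgam decomposition.

### Outline of the proof of Theorem B

Compressing $\Sigma$ along $\sigma$ gives a surface $A$ with two marked points $p,q$. If $\mathcal G$ were finitely presented, its Cayley complex would map to the Teichmüller space of $(A,p,q)$. The image would lie in a region where both handlebodies have meridians that look short.

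On the other hand, $\mathcal G$ contains many subgroups $\mathbb Z^2$, which move $p$ and $q$ independently along a meridian of $W$. A degree argument forces the image of the Cayley complex to meet a specific open set associated with each such subgroup. We choose the subgroup so that, on this open set, the meridians of the two handlebodies twist by very different amounts around one curve. They cannot then both be short.

## 2. Preliminaries

Curves are simple, closed, essential and non-peripheral. Two curves *cross* if their geometric intersection number is positive, and otherwise they *miss* each other. We write $T_c$ for the Dehn twist about $c$, and $d_c$ for the distance between projections to the annulus about $c$ [MM]. A curve on the boundary of a handlebody is *disk-busting* if it crosses every meridian.

For a nonseparating curve $s\subset\Sigma$, let $\Sigma_s$ be the closed surface obtained by cutting along $s$ and collapsing the two new boundary circles to marked points. Let $\delta\ne s$ be a curve in minimal position with $s$. The *pieces* of $\delta$ are the closures in $\Sigma_s$ of the components of $\delta\setminus s$. They are arcs ending at the marked points, unless $\delta$ misses $s$, in which case the only piece is $\delta$.

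If $s$ is a meridian of a handlebody $U$ bounded by $\Sigma$, then $U_s$ denotes $U$ cut along the disk bounded by $s$. We identify $\partial U_s$ with $\Sigma_s$.

We use the following known results. Here and in the lemmas below, $U$ is a handlebody of genus at least two.

**(F1)** (Whitehead, Stallings [St].) A curve missing some meridian of $U$ is conjugate into a proper free factor of $\pi_1U$. Conversely, if finitely many disjoint curves are all conjugate into one proper free factor, then some meridian misses them all.

**(F2)** (Magnus's Freiheitssatz [LS].) If a free factor of a free group contains a nontrivial element of the normal closure of $s$, then it contains a conjugate of $s$.

**(F3)** (Masur–Schleimer [MS, Theorem 10.1].) If $c$ is disk-busting in $U$, then the set of meridians of $U$ has finite $d_c$-diameter.

**(F4)** Let $S$ have positive genus and two punctures. The orbit of any curve under the group of point-pushes of one puncture is dense in $\mathcal{PML}(S)$.

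For (F4), recall that the point-pushing group is normal in the pure mapping class group and contains a pseudo-Anosov element [FM]. The orbit closure therefore contains the attracting laminations of all conjugates of that element. These are dense, by minimality of the action on $\mathcal{PML}(S)$ [FLP].

The first lemma describes the *eyeglass twists* of [FS].

**Lemma 2.1.** *If a meridian $a$ of $V$, a meridian $b$ of $W$, and a curve $c$ bound a pair of pants in $\Sigma$, then $T_aT_bT_c^{-1}\in\mathcal G$.*

*Proof.* Capping the pants with the disk bounded by $a$ gives an annulus in $V$ with boundary $b\cup c$. So both $T_a$ and $T_bT_c^{-1}$ extend over $V$. The argument for $W$ is symmetric. ∎

**Lemma 2.2.** *Let $s$ be a nonseparating meridian of $U$, and let $\delta\ne s$ be a meridian. Either some piece of $\delta$ is a meridian of $U_s$, or $\delta$ misses $s$ and bounds a disk in $\partial U_s$ containing both marked points. The second case does not occur if $\delta$ is nonseparating.*

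*Proof.* This is clear if $\delta$ misses $s$. Otherwise an outermost arc of intersection of the two disks gives a piece $\omega$ that is a loop at one marked point $p$ and bounds a disk in $U_s$.

Suppose $\omega$ bounds a disk in $\partial U_s$. By minimal position, that disk contains the other marked point $q$, and every piece with an end at $q$ has its other end at $p$. Counting $\omega$, there are more ends at $p$ than at $q$. This is impossible, since both numbers equal $i(\delta,s)$. ∎

The next lemma is a relative form of the standard wave argument for disk sets.

**Lemma 2.3.** *Let $s\subset\partial U$ be nonseparating and not a meridian, and put $S=\partial U\setminus s$. There is a nonempty open set $\mathcal U\subset\mathcal{PML}(S)$ such that every curve in $\mathcal U$ has intersection number at least two with every meridian contained in $S$.*

*Proof.* Use geodesic representatives on $\partial U$. Let $\Delta$ be a maximal system of disjoint meridians in $S$. We may assume $\Delta\ne\emptyset$.

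Any other meridian $\delta\subset S$ crosses $\Delta$. An outermost arc of intersection of the disks gives a subarc $\omega\subset\delta$, with interior disjoint from $\Delta$, along which some $\delta_0\in\Delta$ can be surgered into two meridians. These miss $s\cup\Delta$, so they belong to $\Delta$. Hence $\omega$ lies in a pair of pants bounded by curves of $\Delta$. It joins one cuff to itself and separates the other two.

Some multicurve in $S$ meets each curve of $\Delta$ exactly twice. Choose an open neighbourhood $\mathcal U$ of it on whose closure the intersection numbers with the curves of $\Delta$ are positive and have ratios less than $3/2$. By compactness, the length of a curve in $\mathcal U$ is at most a constant times each of these numbers. So, after deleting finitely many points of $\mathcal U$, all these numbers are at least four for every curve in $\mathcal U$.

In each pair of pants as above, such a curve has $(i_1+i_2-i_3)/2>1$ arcs joining any two given cuffs, where the $i_j$ are its intersection numbers with the cuffs. It therefore meets $\omega$ at least twice. ∎

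### Slopes

Let $O$ be a one-holed torus in a surface, and let $w,r\subset O$ be curves meeting once. An essential arc of $O$ has a class $\pm(a[w]+b[r])$ in $H_1(O,\partial O)\cong H_1(O)$. Its *slope* is $a/b$. The slope is finite exactly when the arc crosses $w$. We choose orientations so that $T_w$ adds $1$ to slopes.

Arcs of finite slopes $t=a/b$ and $t'=a'/b'$ meet at least
$$|ab'-a'b|-1\ \ge\ |t-t'|-1 \tag{1}$$
times.

If curves $\delta,\delta'$ in minimal position with $\partial O$ contain such arcs, then also $d_w(\delta,\delta')\ge|t-t'|-1$. To see this, make the arcs straight in a flat punctured torus, and cut along the arc of slope $\infty$. A strand of one arc and a strand of the other meet at least $|t-t'|-1$ times in the resulting annulus about $w$. These intersections are essential, because straight arcs form no bigons or half-bigons.

**Lemma 2.4.** *Suppose $O\subset\partial U$ and $w$ is disk-busting in $U$. There is a constant $C$ such that every meridian of $U$ has an arc in $O$ with slope in $[-C,C]$.*

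*Proof.* No meridian lies in $O$, since otherwise $\partial O$ would be a meridian missing $w$. Every meridian crosses $w$, so it has an arc of finite slope. These slopes are bounded by (F3) and the preceding inequality. ∎

## 3. Two meridians and a metric

Through the proof of Theorem B we assume its hypotheses. Put $A=\Sigma_\sigma=\partial V_\sigma$. This is a closed surface of genus $g-1\ge2$ with marked points $p,q$, and
$$A\setminus\{p,q\}=\Sigma\setminus\sigma .$$
Curves in this subsurface may be isotopic in $A$ without being isotopic in $\Sigma$.

**Proposition 3.1.** *There are meridians $z,w$ of $W$, disjoint from $\sigma$, that are nonseparating in $A$, cross in $A$, and are such that $w$ is disk-busting in $V_\sigma$.*

*Proof.* The curve $\tau_1$ is nonseparating in $A$ and is not a meridian of $V_\sigma$. For a curve $r\subset A$ meeting $\tau_1$ once, let $c$ be the boundary of the one-holed torus neighbourhood of $\tau_1\cup r$. By Lemma 2.3 and (F4), applied to $A\setminus\tau_1$, we can choose $r$ so that $c$ crosses every meridian of $V_\sigma$ that misses $\tau_1$.

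In particular $c$ is not a meridian of $V_\sigma$. So the one-holed torus contains no meridian of $V_\sigma$, and by the choice of $r$ neither does its complement. Thus $c$ is disk-busting in $V_\sigma$. Choose $r$ and its neighbourhood to avoid $p,q$. Then $c$ is a meridian of $W$, being a band sum of two copies of $\tau_1$.

Consider $\tau_2$ and a band sum of $\tau_1$ and $\tau_2$ in $\Sigma\setminus\sigma$. Both are meridians of $W$ that miss $\tau_1$, are nonseparating in $A$, and are not isotopic to $\tau_1$ in $A$. At least one of them, which we call $z$, has nonzero algebraic intersection with $r$. Then $z$ can be isotoped neither into nor out of the one-holed torus. So $z$ crosses $c$ in $A$.

Put $w=T_c^n(z)$ with $n>0$. This is a meridian of $W$, and it crosses $z$ in $A$. A meridian $\delta$ of $V_\sigma$ missing $w$ would satisfy $d_c(\delta,z)\ge n-O(1)$ in $A$. For large $n$, (F3) rules this out. ∎

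Fix such $z$ and $w$. Meridians of $W$ have algebraic intersection number zero, whereas crossing curves in a one-holed torus do not. Therefore
$$z\text{ and }w\text{ cannot be isotoped into a common one-holed torus in }A. \tag{2}$$

Fix a one-holed torus $O\subset A$ containing $w$. For a hyperbolic metric $m$ on the closed surface $A$, let $w_m$ and $O_m$ be the geodesic representatives of $w$ and $O$. Let $B_m$ be the open half of the standard collar of $\partial O_m$ lying outside $O_m$. When $p,q\in B_m$, we can regard $w_m$ and $O_m$ as subsets of $\Sigma\setminus\sigma$.

**Proposition 3.2.** *There is a hyperbolic metric $m_0$ on $A$ such that:*

1. *the curve $z\subset A\setminus\{p,q\}$ is a geodesic;*
2. *$p$ and $q$ lie in $B_{m_0}$ and in an embedded collar of $z$, close to and on opposite sides of a segment of $z$ that crosses $B_{m_0}$;*
3. *the curve $w_0=w_{m_0}\subset\Sigma$ is disk-busting in $W$.*

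*Proof.* Start with any hyperbolic metric for which $z$ is a geodesic. By (2), $z$ crosses $\partial O$. Since $A\setminus z$ is connected, we can move the metric by an isotopy supported in $A\setminus z$ so that condition 2 holds. Call this metric $m$.

Let $F=A_z$. The image of $w_m$ in $F$ is a graph $\Theta$ whose vertices are the two points coming from $z$. By (2), $\Theta$ does not lie in a disk. So it contains an embedded cycle $e$ that is essential in $F$. Regard $e$ as a curve in
$$S=F\setminus\{p,q\}=\partial W_z\setminus\sigma .$$
The curve $\sigma$ is nonseparating in $\partial W_z$ and is not a meridian of $W_z$. By Lemma 2.3 and (F4), there is a point-push $\varphi$ of $p$ such that
$$i(\varphi(e),\delta)\ge2\quad\text{for every meridian }\delta\subset S\text{ of }W_z. \tag{3}$$

Choose the pushing loop to avoid the vertices of $\Theta$. Then $\varphi$ is a diffeomorphism of $A$ that fixes $p$, $q$ and $z$, and is isotopic to the identity of $A$. The metric $m_0=\varphi_*m$ still satisfies conditions 1 and 2, and $w_0=\varphi(w_m)$.

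We claim that no meridian $v$ of $W$ misses both $\sigma$ and $w_0$. Suppose $v$ does. Then $v\ne z$, so Lemma 2.2 applies to $z$ and $v$, giving two cases.

- Some piece of $v$ is a meridian of $W_z$. It lies in $S$ and meets $\varphi(\Theta)$ in at most one point, a vertex. This contradicts (3).
- The curve $v$ bounds a disk in $\partial W_z$ containing both vertices. This disk then contains $\varphi(\Theta)$, although $\varphi(e)$ is essential.

This proves the claim. In particular $w_0$ is not itself a meridian, so $w_0\ne1$ in $\pi_1W$.

Since $w_0$ is isotopic in $A$ to the meridian $w$, it lies in the normal closure of $\sigma$ in $\pi_1W$. If $w_0$ were not disk-busting, it would be conjugate into a proper free factor. By (F2), $\sigma$ would be conjugate into the same factor. By (F1), some meridian would then miss both curves, contradicting the claim. ∎

## 4. An unavoidable subset of Teichmüller space

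Let $\mathcal T$ be the Teichmüller space of $A$ with the two marked points $p,q$. We view it as the space of hyperbolic metrics on the *closed* surface $A$, modulo diffeomorphisms isotopic to the identity relative to $\{p,q\}$. It is a contractible manifold. The pure mapping class group $P=\mathrm{PMod}(A,p,q)$ acts on it properly discontinuously.

Mapping classes of $\Sigma$ that preserve $\sigma$ and each of its sides act on $\mathcal T$ through $P$. Let $\mathcal G_\sigma$ be the group of such classes in $\mathcal G$.

Let $z_p,z_q$ be the curves through $p,q$ that are equidistant from $z$ in the metric $m_0$. Let $z_1,z_2$ be parallel curves slightly farther from $z$ than $z_p,z_q$ respectively. In $\Sigma$, the curves $\sigma,z,z_j$ bound a pair of pants. By Lemma 2.1,
$$e_j=T_\sigma T_zT_{z_j}^{-1}\in\mathcal G_\sigma\qquad(j=1,2).$$
These two elements commute. On $(A,p,q)$, the element $e_1$ pushes $p$ once around $z_p$, and $e_2$ pushes $q$ once around $z_q$. Put $Z=\langle e_1,e_2\rangle$.

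Fix lifts $\tilde p,\tilde q$ in the universal cover of $A$. The preimage of $B_m$ is a disjoint union of strips. We label each strip by its stabilizer in the deck group, so that the labels do not depend on $m$. Let $B_m^1$ and $B_m^2$ be the strips that contain $\tilde p$ and $\tilde q$ respectively when $m=m_0$. Define
$$\Omega=\{[m]\in\mathcal T:\ \tilde p\in B_m^1,\ \tilde q\in B_m^2\}.$$
This is an open set. Let $\Omega_0$ be its component containing $[m_0]$.

On $\Omega$ the subsurface $O_m$ varies continuously and avoids $p,q$. Hence
$$[m]\in\Omega_0\ \Longrightarrow\ O_m\text{ is isotopic to }O_{m_0}\text{ in }\Sigma\setminus\sigma. \tag{4}$$

**Proposition 4.1.** *Let $X$ be a connected CW complex with $H_1(X)=0$ and a free cellular action of $Z$. The image of every $Z$-equivariant continuous map $X\to\mathcal T$ meets $\Omega_0$.*

*Proof.* Let $\tilde z_p$ be the lift of $z_p$ through $\tilde p$, and let $\zeta_1$ generate its stabilizer in the deck group. Define $\tilde z_q$ and $\zeta_2$ likewise. By Proposition 3.2, the axis of $\zeta_j$ crosses the strip $B_m^j$.

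With suitable choices of generators,
$$e_1^ke_2^l\,\Omega=\{[m]:\ \tilde p\in\zeta_1^kB_m^1,\ \tilde q\in\zeta_2^lB_m^2\}.$$
For each $j$, the strips $\zeta_j^kB_m^j$ are pairwise disjoint. They leave every compact set as $|k|\to\infty$, locally uniformly in $m$. So the translates of $\Omega$ are pairwise disjoint and form a locally finite family. In particular $Z\cong\mathbb Z^2$ embeds in $P$. Being torsion-free, it acts freely on $\mathcal T$.

*A map to the 2-sphere.* Take the signed distance of $\tilde p$ from the geodesic edge of $B_m^1$, divide by the width of the strip, and truncate to $[0,1]$. Call the result $u_1(m)$. Define $u_2(m)$ in the same way from $\tilde q$ and $B_m^2$. Then $u=(u_1,u_2)$ is continuous on $\mathcal T$, and $\Omega=u^{-1}((0,1)^2)$.

Define
$$\bar u:\mathcal T/Z\longrightarrow[0,1]^2/\partial[0,1]^2=S^2$$
to be $u$ on the image of $\Omega_0$ and the base point elsewhere. This map is continuous. Indeed, the translates of $\Omega_0$ are disjoint and locally finite, and $u$ sends the frontier of $\Omega_0$ to the boundary of the square.

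*A torus of degree one.* Start from $m_0$, and slide $p$ along $z_p$ and $q$ along $z_q$ independently. This defines a $Z$-equivariant map $\Pi:\mathbb R^2\to\mathcal T$.

The level curves of $u_1$ in $B^1_{m_0}$ are equidistant curves of its geodesic edge. The curve $\tilde z_p$ meets each exactly once, because in the disk model they are circular arcs with linked endpoints. The same holds for $\tilde z_q$. Thus $\Pi^{-1}(\Omega)$ is one open rectangle, which $u\circ\Pi$ maps homeomorphically onto $(0,1)^2$. Its image under $\Pi$ is connected and contains $[m_0]$, so it lies in $\Omega_0$.

It follows that the composite
$$\mathbb R^2/Z\to\mathcal T/Z\to S^2$$
has degree $\pm1$. So $\bar u$ is nonzero on $H_2(\mathcal T/Z)=H_2(Z)$.

*Conclusion.* An equivariant map $X\to\mathcal T$ induces the first map in the exact sequence of the covering $X\to X/Z$:
$$H_2(X/Z)\to H_2(Z)\to H_1(X)_Z=0 .$$
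That map is therefore onto, and the composite $X/Z\to\mathcal T/Z\to S^2$ is not constant. So the image of $X$ meets a translate of $\Omega_0$. By equivariance it meets $\Omega_0$. ∎

## 5. Projecting the Goeritz group

Call $[m]\in\mathcal T$ *$R$-short* if the following hold.

1. The injectivity radius of $(A,m)$ is at least $1/R$.
2. Some meridian of $V_\sigma$ has length at most $R$.
3. For some meridian of $W$, each of its pieces in $A$ is isotopic relative to $\{p,q\}$ to an arc or curve of length at most $R$.

The next construction uses the Masur–Minsky projection of markings to a subsurface [MM].

**Proposition 5.1.** *Suppose $\mathcal G$ is of type $FP_2$. Then $\mathcal G$ acts freely and cellularly on a connected 2-complex $X$ with $H_1(X)=0$. Moreover there are a number $R$ and a $\mathcal G_\sigma$-equivariant continuous map $\Phi:X\to\mathcal T$ whose image consists of $R$-short points.*

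*Proof.* Since $\mathcal G$ is of type $FP_2$, it is finitely generated, and the first homology of its Cayley graph is a finitely generated $\mathbb Z\mathcal G$-module. Attach finitely many free orbits of 2-cells to kill this homology. This gives $X$.

Choose a finite set $\mu$ of curves that fills $\Sigma$ and contains a meridian of $W$ and two distinct nonseparating meridians of $V$. For $\gamma\in\mathcal G$, let $\mu_\gamma$ be the set of pieces in $A$ of the curves of $\gamma\mu$ other than $\sigma$. We take these up to isotopy relative to $\{p,q\}$. The set $\mu_\gamma$ fills $A\setminus\{p,q\}$, so its stabilizer in $P$ is finite.

There is a constant $I$ with the following property: if $\gamma,\gamma'$ are adjacent vertices of $X$, then any two members of $\mu_\gamma\cup\mu_{\gamma'}$ cross at most $I$ times. Indeed, cutting along $\sigma$ creates no crossings, and the pairs $(\gamma\mu,\gamma'\mu)$ fall into finitely many $\mathcal G$-orbits.

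On a fixed surface, systems of distinct arcs and curves with pairwise intersection numbers at most $I$ have bounded cardinality. They therefore fall into finitely many mapping class group orbits. Hence the sets $\mu_\gamma$ fall into finitely many $P$-orbits, and so do the pairs $(\mu_\gamma,\mu_{\gamma'})$ for adjacent vertices.

Since stabilizers are finite, we can assign a finite nonempty subset $Q(\nu)\subset\mathcal T$ to every set $\nu$ in these orbits, $P$-equivariantly. Choose $\Phi(\gamma)\in Q(\mu_\gamma)$, equivariantly under $\mathcal G_\sigma$. By the finiteness of orbits of pairs, adjacent vertices have images at uniformly bounded Teichmüller distance.

Extend $\Phi$ equivariantly over edges by geodesics, and over 2-cells by coning along geodesics. The attaching loops have bounded length. So there is a constant $D$ such that every point of $\Phi(X)$ lies within distance $D$ of some $Q(\mu_\gamma)$.

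The closed $D$-neighbourhood of $Q(\nu)$ is compact. On it the injectivity radius is bounded below, and the members of $\nu$ have representatives of bounded length. These bounds depend only on the $P$-orbit of $\nu$, so a single $R$ works for all $\mu_\gamma$.

Finally, $\gamma$ preserves the meridians of both handlebodies. Thus $\mu_\gamma$ contains all the pieces of a meridian of $W$. Also $\gamma\mu$ contains a nonseparating meridian of $V$ other than $\sigma$, so by Lemma 2.2 some member of $\mu_\gamma$ is a meridian of $V_\sigma$. ∎

## 6. Proofs of Theorems A and B

*Proof of Theorem B.* Suppose $\mathcal G$ is of type $FP_2$, and take $X,\Phi,R$ from Proposition 5.1. We measure slopes in every one-holed torus isotopic in $A$ to $O$ using one fixed basis of $H_1(O)\subset H_1(A)$, with $w$ of slope $\infty$.

The curve $w$ is disk-busting in $V_\sigma$, and $w_0$ is disk-busting in $W$. By Lemma 2.4 there is a constant $C$ such that:

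- **(a)** every meridian of $V_\sigma$ has an arc in $O\subset A$ with slope in $[-C,C]$;
- **(b)** every meridian of $W$ has an arc in $O_{m_0}\subset\Sigma$ with slope in $[-C,C]$.

Let $N>0$, and let $f=T_w^N$ be the power of the twist about the *meridian* $w\subset\Sigma\setminus\sigma$ of $W$. The map $f$ preserves $\sigma$ and the set of meridians of $W$. In $A$ it preserves the isotopy class of $O$ and adds $N$ to slopes. Thus (b) gives:

- **(c)** every meridian of $W$ has an arc in $f(O_{m_0})\subset\Sigma$ with slope in $[N-C,N+C]$.

The elements $fe_jf^{-1}$ are eyeglass twists for the meridians $\sigma$ and $f(z)$. So $fZf^{-1}\subset\mathcal G_\sigma$, although $f$ itself need not lie in $\mathcal G$. Let $Z$ act on $X$ through this conjugate. Then $f^{-1}\circ\Phi$ is $Z$-equivariant.

By Proposition 4.1, there is an $R$-short point $[m]\in f(\Omega_0)$. By (4), the subsurface $O_m$ avoids $p,q$ and is isotopic to $f(O_{m_0})$ in $\Sigma\setminus\sigma$. We now find two short geodesic arcs in $O_m$.

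First, take a geodesic meridian of $V_\sigma$ of length at most $R$. By (a), it contains an arc $\alpha$ of $O_m$ with length at most $R$ and slope in $[-C,C]$.

Second, take a meridian of $W$ whose pieces have representatives of length at most $R$. Put it in minimal position with $\sigma\cup\partial O_m$ in $\Sigma$. By (c), some piece $b$ contains an arc $b_0$ of $O_m$ with slope in $[N-C,N+C]$.

In the universal cover of $A\setminus\{p,q\}$, a lift of $b_0$ joins two lifts of $\partial O_m$. By minimal position, both separate the ends of the corresponding lift of $b$. So the lift of the short representative of $b$ has a subpath of length at most $R$ joining the same two lines. Project this subpath and straighten it in $A$, fixing its endpoints. Since $O_m$ has geodesic boundary, the result is a geodesic arc $\beta$ of $O_m$. It has length at most $R$ and the same slope as $b_0$.

By (1), $\alpha$ and $\beta$ meet at least $N-2C-1$ times. On the other hand, each can be cut into at most $R^2+1$ segments of length less than $1/R$. Two such segments cross at most once, by the bound on the injectivity radius. Hence
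$$N-2C-1\le(R^2+1)^2 .$$
Neither $C$ nor $R$ depends on $N$, so large $N$ gives a contradiction. ∎

*Proof of Theorem A.* Call a splitting a *double* if its two handlebodies have the same meridians. A double of genus $h$ is a splitting of $\#^h(S^1\times S^2)$. In a splitting that is not a double, every complete meridian system of either handlebody contains a curve that is not a meridian of the other.

Suppose $\Sigma=\Sigma_1\#\Sigma_2$ has genus at least three, where both summands have positive genus and neither is a double. We may assume $\Sigma_2$ has genus at least two. On the $\Sigma_1$ side, choose a nonseparating meridian $\sigma$ of $V$ that is not a meridian of $W$. On the $\Sigma_2$ side, choose $\tau_1,\tau_2$ from a complete meridian system for $W$, with $\tau_1$ not a meridian of $V$. Theorem B then applies.

If $M$ has no $S^1\times S^2$ summand, every reducible splitting of genus at least three has this form. Every splitting of $S^3$ or of a lens space of genus at least two is stabilized, hence reducible [Wa, BO]. Reducible genus two splittings have finitely presented Goeritz groups by [CK2]. ∎

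The genus one splitting of $S^3$ is not a double. So the same argument proves the assertion about stabilized splittings made after Theorem B.

## 7. Goeritz groups that are not finitely generated

In this section, distance means distance in the curve graph.

**Theorem 7.1.** *Let $g\ge4$. Let $\sigma$ and $\tau$ be disjoint meridians of $V$ and $W$ respectively, with nonseparating union. Suppose that $\tau$ has distance at least four in $\Sigma_\sigma$ from every meridian of $V_\sigma$, and that $\sigma$ has distance at least four in $\Sigma_\tau$ from every meridian of $W_\tau$. Then $\mathcal G$ has a finite-index subgroup that surjects onto a free group of infinite rank.*

*Proof.* Let $F$ be obtained from $\Sigma$ by compressing along both curves. It has genus $g-2\ge2$, with marked points $p,q$ coming from $\sigma$ and $p',q'$ coming from $\tau$.

*Step 1: $\mathcal G$ fixes $\sigma$ and $\tau$.* Let $\delta,\delta'$ be their images under an element of $\mathcal G$, and make all four curves geodesic. If $\delta\ne\sigma$, then by Lemma 2.2 some piece $\omega\subset\Sigma_\sigma$ of $\delta$ is a meridian of $V_\sigma$. Likewise, if $\delta'\ne\tau$, some piece $\omega'\subset\Sigma_\tau$ of $\delta'$ is a meridian of $W_\tau$.

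The curves $\delta$ and $\delta'$ are disjoint. So if $\delta=\sigma$ and $\delta'\ne\tau$, then $\omega'$ misses $\sigma$, contrary to hypothesis. The symmetric case is also impossible.

Suppose then that $\delta\ne\sigma$ and $\delta'\ne\tau$. The image of $\omega$ in $F$ is a graph with vertices $p',q'$, and at most one of its edges passes through $p$ or $q$. Since $\omega\cup\tau$ fills $\Sigma_\sigma$, this graph carries all of $H_1(F)$. After deleting that edge, it still contains an embedded nonseparating cycle $e$.

In $\Sigma_\tau$, the curve $e$ misses $\sigma$. It meets $\omega'$ in at most one point, namely $p'$ or $q'$. So $\sigma$ and $\omega'$ have distance at most three, a contradiction.

*Step 2: a finite-index subgroup.* The surface $\Sigma_\sigma\setminus\tau$ is incompressible in $V_\sigma$. Moreover, every incompressible annulus in $V_\sigma$ that misses $\tau$ is boundary-parallel. Otherwise a boundary compression would give a meridian missing the boundary of the annulus, and hence within distance two of $\tau$.

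Thus $(V_\sigma,\tau)$ is an acylindrical pared manifold. Such a pair has finite mapping class group, by Johannson's theorem [Jo, §27]. The same holds for $(W_\tau,\sigma)$.

Let $E\subset\mathcal G$ consist of the elements that fix all four marked points and become trivial in both $\mathrm{PMod}(F,p',q')$ and $\mathrm{PMod}(F,p,q)$. By Step 1 and the preceding paragraph, $E$ has finite index in $\mathcal G$.

*Step 3: a free quotient.* Forgetting $q$ and $q'$ gives a homomorphism $E\to\mathrm{PMod}(F,p,p')$. Its image becomes trivial when either remaining point is forgotten. By the Birman exact sequence, the image lies in
$$J=\ker\big(\pi_1(F\setminus\{p'\},p)\to\pi_1(F,p)\big).$$
This is the fundamental group of a plane with infinitely many discrete punctures, so it is free of infinite rank.

The group $J$ is normally generated by the push of $p$ around $p'$. Hence it is generated by the twists $T_c$, where $c$ bounds a neighbourhood of an embedded arc from $p$ to $p'$. Choose such an arc to avoid $q,q'$. Then $\sigma,\tau,c$ bound a pair of pants in $\Sigma$, so $T_\sigma T_\tau T_c^{-1}\in\mathcal G$ by Lemma 2.1.

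This element lies in $E$, because $c$ becomes peripheral when either $p$ or $p'$ is forgotten. It maps to $T_c^{-1}$. So $E\to J$ is onto. ∎

*Proof of Theorem C.* Fix disjoint curves $\sigma,\tau\subset\Sigma$ with nonseparating union. Splittings of arbitrarily large distance exist in genus $g-1$ [He], and all nonseparating curves are equivalent under homeomorphism. So we can choose a handlebody bounded by $\Sigma_\sigma$ whose meridians have distance at least four from $\tau$. Attach a 1-handle with meridian $\sigma$ to obtain $V$. Construct $W$ symmetrically. By Theorem 7.1, $\mathcal G$ is not finitely generated.

The surface $F$ cuts $M$ into two manifolds. One is $V_\sigma$ with a 2-handle attached along $\tau$, and the other is $W_\tau$ with a 2-handle attached along $\sigma$. Each has a Heegaard splitting of distance at least three, because every meridian of a compression body with a single 2-handle misses the attaching curve.

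An essential surface $S$ bounds the distance of a splitting by $2-\chi(S)$ [S1]. So neither manifold contains an essential sphere, disk, annulus or torus. Therefore $M$ is Haken, atoroidal and not Seifert fibered. By Thurston's hyperbolization theorem it is hyperbolic. ∎

## 8. Unknotted arcs in a handlebody

Let $H$ be a handlebody of genus $h\ge2$, and let $K$ be the fundamental group of the space of oriented boundary-parallel arcs in $H$. By [S2], $K$ has index at most two in the isotopy subgroup of the mapping class group of the genus $h+1$ splitting of $H$. The latter group is asserted to be finitely presented in [I2, Theorem 1.3]. The following proposition shows that it is not.

**Proposition 8.1.** *The vector space $H_2(K;\mathbb Q)$ is infinite-dimensional.*

*Proof.* Let $\tilde A$ be the boundary of the universal cover $\tilde H$, and put
$$Y=(\tilde A\times\tilde A)/\pi_1H,$$
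with the diagonal action. This is an oriented aspherical 4-manifold. Sending an arc to the endpoints of one of its lifts maps the space of arcs to $Y$. Since $Y$ is aspherical, the induced map on $H_2$ factors through $H_2(K)$.

Let $z$ be a meridian, and let $D^2\times[0,1]$ be a neighbourhood of its disk. Join any point of $\partial D^2\times0$ to any point of $\partial D^2\times1$ by a path running straight to the centre of this cylinder and straight out again, with the corner smoothed. This is a torus of boundary-parallel arcs. Let $t_z\in H_2(Y)$ be its class.

Let $\gamma$ be a loop in $\partial H$ that is nontrivial in $\pi_1H$, and let $\tilde\gamma\subset\tilde A$ be a lift. The cylinder $(\tilde\gamma\times\tilde\gamma)/\langle\gamma\rangle$ maps properly to $Y$. Intersection with it defines a class $c_\gamma\in H^2(Y)$. Up to a universal sign,
$$c_\gamma(t_z)=\sum_{\tilde z\bmod\langle\gamma\rangle}(\tilde\gamma\cdot\tilde z)^2,$$
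where $\tilde z$ runs over the lifts of $z$.

Each $\tilde z$ bounds a disk separating $\tilde H$. Its term is $1$ if this disk separates the ends of $\tilde\gamma$, and $0$ otherwise. So if $z$ is dual to a member $b$ of a basis of $\pi_1H$, then $c_\gamma(t_z)$ is the number of letters $b^{\pm1}$ in the cyclically reduced word of $\gamma$.

Fix a basis $a,b,\dots$ of $\pi_1H$. Let $\gamma_j$ represent $ab^j$. Let $z_n$ be a meridian dual to $b$ in the basis $ab^n,b,\dots$, which is obtained by handle slides. Since $ab^j=(ab^n)b^{j-n}$,
$$c_{\gamma_j}(t_{z_n})=|j-n|.$$
Hence $c_{\gamma_{j+1}}-2c_{\gamma_j}+c_{\gamma_{j-1}}$ takes the value $2$ on $t_{z_j}$ and vanishes on every other $t_{z_n}$. The classes $t_{z_n}$ are therefore linearly independent, and they lie in the image of $H_2(K;\mathbb Q)$. ∎
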